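\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{MT}[theorem]{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\def\AA{{\mathbf A}}
\def\CC{{\mathbf C}}
\def\FF{{\mathbf F}}
\def\QQ{{\mathbf Q}}
\def\RR{{\mathbf R}}
\def\TT{{\mathbf T}}
\def\ZZ{{\mathbf Z}}
\def\cA{{\mathcal A}}
\def\cF{{\mathcal F}}
\def\cK{{\mathcal K}}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\gc{{\mathfrak c}}
\DeclareMathOperator{\Sp}{Sp}

\begin{document}

\title[Multiplicities in a topological type]{Thom-Sebastiani sums and the multiplicities occurring in a topological type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection{}Let $f$ and $g$ be reduced germs of holomorphic functions vanishing at the origin of $\CC^n$. They have the same \emph{topological type} if a germ of homeomorphism of $(\CC^n,0)$ carries $f^{-1}(0)$ onto $g^{-1}(0)$. Zariski \cite{Z} asked whether $f$ and $g$ must then have the same multiplicity. This is so for plane curves, when one of the multiplicities is $1$ (A'Campo \cite{AC}, L\^e \cite{Le}), and when one of them is $2$ and $n=3$ (Navarro Aznar \cite{NA}). For isolated singularities, McLean \cite{Mc} recovered the multiplicity from the embedded contact structure of the link, and Fern\'andez de Bobadilla and Pe\l ka \cite{BP} proved that it is constant in $\mu$-constant families.

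In the other direction, Du Bois and Michel \cite{DM} found topologically distinct plane curves with the same integral Seifert form. It is also our recollection, which we have not been able to verify, that a counterexample to Zariski's question with multiplicities $2$ and $3$, in many variables, was announced by OpenAI in 2026, and that it relies on spectra modulo $2$ and on the arithmetic of Seifert forms. We use no result from that work, and we claim no priority for a bare negative answer or for this general strategy.

\bigskip

There remains the problem of deciding which multiplicities can occur together. Is their difference, or their ratio, bounded? Does invariance hold once the multiplicities are large? We show that, when the dimension is left free, the theorem of A'Campo and L\^e is the only restriction: \emph{for every $r$, there is a single topological type of isolated hypersurface singularities containing germs of each of the multiplicities $2,3,\dots,r$.}

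\subsection{}Throughout the paper, a \emph{singularity} is a complex polynomial which vanishes at the origin and has an isolated critical point there. We write $f\oplus f'$ for the sum of two singularities in disjoint sets of variables. Its multiplicity is the smaller of the two multiplicities.

The spectrum of a singularity $f$ in $n$ variables is a family of $\mu(f)$ rational numbers $\alpha$ in $(0,n)$, symmetric about $n/2$, such that the numbers $\exp(2\pi i\alpha)$ are the eigenvalues of the monodromy \cite{St2}. We put $\Sp(f)=\sum t^\alpha$ and consider the real exponential sums
$$
E_k(f)=\sum_\alpha \exp\bigl(\pi i k(\alpha-n/2)\bigr),\qquad k\in\ZZ .
$$
For given $n$, knowing these sums amounts to knowing the spectrum modulo $2$. They are all equal to $1$ for a nondegenerate quadratic form.

\begin{prop}\label{spectrum}(See \cite{V}, \cite{SS} and \cite{St1}.)
\begin{enumerate}
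\item[(1)] We have $E_k(f\oplus f')=E_k(f)\,E_k(f')$.
\item[(2)] If $f$ is weighted homogeneous of degree $1$, with weights $w_1,\dots,w_n$ in $(0,1)$, then
$$
\Sp(f)=\prod_{j}\frac{t^{w_j}-t}{1-t^{w_j}}.
$$
\end{enumerate}
\end{prop}

To match two spectra modulo $2$, one is thus led to look for multiplicative relations between cyclotomic integers. Here we need a relation in which a singularity of low multiplicity occurs on one side only. The idea is to use addition as well. We construct singularities of high multiplicity, with finite monodromy, whose sums $E_k$ are given by expansions in powers of a fixed algebraic integer, with digits that can be chosen freely (Proposition \ref{blocks}). These expansions fill a large box in a lattice, and inside such a box one can write down telescoping products. This gives the required equality of spectra modulo $2$ (Theorem \ref{real}). Further sums turn it into an isomorphism of integral Seifert forms (Theorem \ref{integral}), from which the main result follows (Theorem \ref{MT}).

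\section{Milnor lattices with finite monodromy}

\subsection{}\label{facts}Let $f$ be a singularity in $n$ variables. We denote by $H(f)$ the reduced integral homology of its Milnor fiber in degree $n-1$, by $h$ the monodromy, by $S$ the intersection form and by $L$ the Seifert form; see \cite{AGV}. The form $L$ is unimodular and $h$-invariant, and it determines $S$ and $h$. Conversely, over any ring of coefficients over which $1-h$ is invertible, $S$ is unimodular and the pair $(S,h)$ determines $L$.

By \cite{ST} and \cite{Sak}, we have $H(f\oplus f')=H(f)\otimes H(f')$, with monodromy $h\otimes h'$ and Seifert form $\pm L\otimes L'$. The sign depends only on the numbers of variables.

We shall need the following consequence of the polarization of the vanishing cohomology.

\begin{theorem}\label{signature}(See \cite{St2} and \cite{N}.)
Assume that $h$ has finite order and that $1$ is not an eigenvalue. Let $0<a<1$, and consider the hermitian form $i^{n-1}S(v,\bar w)$ on the eigenspace of $h$ for $\exp(2\pi i a)$. Its two indices of inertia are, in an order depending only on $n$, the numbers of spectral numbers congruent to $a$ and to $a+1$ modulo $2$.
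\end{theorem}

\subsection{}From now on $p\geq 7$ is a prime number and $M=3p$. For $\ell\in\{3,p\}$, let $C_\ell$ be the subgroup of order $\ell$ of $\ZZ/M$. If $h^M=1$, the group $\ZZ/M$ acts on $H(f)$ through $h$.

\begin{definition}A singularity $f$ is \emph{admissible} if it has an even number of variables, if $h^M=1$, and if $H^1(C_\ell,H(f))=0$ for $\ell=3$ and $\ell=p$.
\end{definition}

\begin{lem}\label{modules}A sum of admissible singularities is admissible. If $f$ and $g$ are admissible and their monodromies have the same characteristic polynomial, then $H(f)\otimes\ZZ_\ell$ and $H(g)\otimes\ZZ_\ell$ are isomorphic $\ZZ_\ell[h]$-modules for $\ell=3,p$.
\end{lem}

\begin{proof}Let $W$ be a finite unramified extension of $\ZZ_\ell$ and let $P$ be a $W[C_\ell]$-lattice with $H^1(C_\ell,P)=0$. We recall why $P$ is the sum of a free module and a trivial one. Let $\sigma$ generate $C_\ell$. The submodule $(\sigma-1)P$ is the kernel of the norm, so it is saturated, and it is free over the discrete valuation ring $W[\zeta_\ell]$, say with basis $(\sigma-1)e_1,\dots,(\sigma-1)e_c$. The norm is congruent to $(\sigma-1)^{\ell-1}$ modulo $\ell$, so the norms of the $e_i$ are independent in $P/\ell P$. Hence the map $W[C_\ell]^c\to P$ given by the $e_i$ is injective modulo $\ell$. Its cokernel is a lattice with trivial action, and the extension splits since $H^1(C_\ell,W[C_\ell])=0$.

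The case $W=\ZZ_\ell$ gives the first statement. For the second, decompose $H(f)\otimes\ZZ_\ell$ according to the factors of $\ZZ_\ell[C_{M/\ell}]$, which are unramified. In each component, the ranks of the free and trivial parts can be read off from the characteristic polynomial.
\end{proof}

\begin{lem}\label{smith}Let $f$ be a weighted homogeneous singularity in an even number of variables, with weights $u_j/M$, where the $u_j$ are integers with $0<u_j<M$. Assume that, for $\ell=3$ and for $\ell=p$, the number of $u_j$ prime to $\ell$ is even. Then $f$ is admissible.
\end{lem}

\begin{proof}The monodromy comes from the diagonal action of $\ZZ/M$ on $f^{-1}(1)$. The subspace fixed by $C_\ell$ has even codimension, and the restriction $f'$ of $f$ to it has an isolated critical point. The Tate hypercohomology of $C_\ell$ with values in reduced chains is the same for $f^{-1}(1)$ and for its fixed locus $f'{}^{-1}(1)$ (\cite{Br}, VII.10). Each of these spaces has its reduced homology in a single degree, which is $-1$ for the empty set, and the two degrees have the same parity. Thus $H^1(C_\ell,H(f))$ is a Tate cohomology group of odd degree of a lattice with trivial action, and it vanishes.
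\end{proof}

\section{An addition formula}

\subsection{}For odd $N$, we set $\Delta_N=z^N+zX^2$. This singularity is weighted homogeneous, with weights $1/N$ and $(N-1)/2N$.

The next statement belongs to the theory of the series $G+z^N$, for which the Milnor number, the characteristic polynomial and the spectrum were computed by Iomdin \cite{I}, Siersma \cite{Si}, Steenbrink \cite{St3} and M. Saito \cite{Sa}. We use the familiar decomposition of the Milnor fiber, but we need it at the level of lattices, so we give the proof.

\begin{prop}\label{addition}Let $G(z,x)$ be a weighted homogeneous polynomial of degree $1$ in $n\geq4$ variables, with positive weights and with $z$ of weight $1/p$, such that $G(0,x)$ is a singularity. Assume that the critical locus of $G$ is a union of lines $\Sigma_1,\dots,\Sigma_s$. Assume also that a neighborhood of $\Sigma_i\setminus\{0\}$ carries holomorphic coordinates $(z,X,X')$ in which $\Sigma_i$ is given by $X=X'=0$ and
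$$
G=zX^2+g_i(X'),
$$
with $g_i$ a singularity. Then, for small $\varepsilon>0$, the polynomials $G+\varepsilon z^p$ and $G+\varepsilon z^M$ are singularities, and after inverting $2$ there is an isomorphism
$$
H(G+\varepsilon z^M)\oplus\bigoplus_i H(\Delta_p\oplus g_i)\simeq
H(G+\varepsilon z^p)\oplus\bigoplus_i H(\Delta_M\oplus g_i)
$$
compatible with the intersection forms and the monodromies.
\end{prop}

\begin{proof}For the moment we allow the weight of $z$ to be $1/D$ with $D\in\{3,p\}$, and we take $N\in\{p,M\}$. By homogeneity, the critical values $(z,u)$ of the map $(z,G)$ lie on the line $u=0$ and on finitely many curves $u=cz^D$ with $c\neq0$. Choose a closed Milnor ball $B$ for $G(0,x)$. Then choose $\rho>0$ such that the hypersurfaces $G(z,\cdot)=u$ are transverse to $\partial B$ for $|z|\leq3\rho$ and small $u$. Set $\delta_0=\varepsilon(2\rho)^N$ and
$$
\cF_\delta=\bigl\{(z,x)\bigm| |z|\leq 3\rho,\ x\in B,\ G+\varepsilon z^N=\delta\bigr\},\qquad |\delta|\leq\delta_0 .
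$$

Let $\varepsilon$ be small. At a critical point of $G+\varepsilon z^N$ with $z\neq0$ we have $Dcz^{D-1}+N\varepsilon z^{N-1}=0$, where $c$ is zero or one of the above constants. Hence the origin is the only critical point with $|z|\leq3\rho$. Moreover, over the annulus $\rho\leq|z|\leq3\rho$, the curve $u=\delta-\varepsilon z^N$ meets the set of critical values only where $\varepsilon z^N=\delta$, and never where $|z|=3\rho$. So the $\cF_\delta$ form a fibration over $0<|\delta|\leq\delta_0$. The function $z$ on $\cF_0$ is a fibration over the punctured disc, and its central fiber is a cone, so $\cF_0$ is contractible. It follows that the inclusion of the Milnor fiber of $G+\varepsilon z^N$ in $\cF_\delta$ is a homology isomorphism for small $\delta\neq 0$. We may therefore compute with the fibration over $|\delta|=\delta_0$, whose fiber we denote by $\cF$.

Let $\cF'$ be the part of $\cF$ where $|z|\leq\rho$. There $|\varepsilon z^N|<\delta_0$. Letting the coefficient of $z^N$ decrease to $0$, we see by Ehresmann's theorem that the fibration with fiber $\cF'$ is isomorphic to the one defined by $G=\delta$, $|z|\leq\rho$. In particular it does not depend on $N$.

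Consider the disjoint tubes
$$
T_i=\bigl\{\rho\leq|z|\leq3\rho,\ |z||X|^2+|X'|^2\leq\sigma^2\bigr\},
$$
where $\sigma$ is a small Milnor radius for $X^2+g_i$, chosen before $\varepsilon$. After removing the interiors of the tubes, the part of $\cF$ over the annulus is a fiber bundle whose fibers are manifolds with boundary. Hence $\cF$ has the same homology as the union of $\cF'$ and the $\cF\cap T_i$.

The intersection $\cF'\cap T_i$ is a bundle over the circle $|z|=\rho$, with fiber the Milnor fiber of $X^2+g_i$. Since $\delta-\varepsilon z^N$ does not wind around $0$ along this circle, the monodromy of the bundle is $X\mapsto-X$, which acts by $-1$ on reduced homology. So $\cF'\cap T_i$ has the $\ZZ[1/2]$-homology of a circle. As $n\geq4$, the Mayer-Vietoris sequence gives, with coefficients in $\ZZ[1/2]$,
\begin{equation}\label{split}
H(G+\varepsilon z^N)\simeq H_{n-1}(\cF')\oplus\bigoplus_i H_{n-1}(\cF\cap T_i).\tag{$*$}
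\end{equation}
This decomposition is orthogonal, because the pieces have disjoint interiors. It is stable under the monodromy, because they form subfibrations. The $i$-th term of the sum depends only on $g_i$, $N$ and $(\rho,\sigma,\varepsilon)$.

We now apply \eqref{split} for $N=p$ and $N=M$, with the same $(\rho,\sigma,\varepsilon)$, to $G$ and to the polynomials $G_i=zX^2+X^3+g_i$. The latter have $D=3$ and a single critical line, along which the coordinate $X(1+X/z)^{1/2}$ gives the required normal form. For them, the description of the critical values used above comes from the homogeneous summand $zX^2+X^3$. Finally, $G_i+\varepsilon z^N$ is right equivalent to $\Delta_N\oplus g_i$. Both sides of the asserted isomorphism are thus sums of the same terms.
\end{proof}

\subsection{}We shall use the plane curve
$$
e(y,y')=y^M+y\,y'{}^{(M-1)/2},
$$
which has weights $1/M$ and $2/M$, and we set
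$$
\theta_k=E_k(e),\qquad \beta_k=E_k(z_1^p+z_2^p),\qquad \gamma_k=E_k(\Delta_M)-E_k(\Delta_p).
$$

\begin{prop}\label{blocks}Let $a$ be an odd positive integer and let $t_0,\dots,t_J$ be nonnegative integers whose sum $s$ satisfies $1\leq s\leq\binom a2$. There exists an admissible singularity $F$ of multiplicity $p$, in $a+1+2J$ variables, such that for all $k$
$$
E_k(F)=\beta_k^{(a+1)/2}\,\theta_k^J+\gamma_k\sum_{j=0}^Jt_j\theta_k^j .
$$
\end{prop}

We call such an $F$ a \emph{block of format} $(a,J,s)$.

\begin{proof}Choose distinct points $P_1,\dots,P_s$ of $\CC^a$, each having two coordinates equal to $1$ and the others equal to $0$. Choose integers $j_1,\dots,j_s$ among which each $j$ occurs $t_j$ times. For each $i$, some monomial $x_\alpha x_{\alpha'}$ is equal to $1$ at $P_i$ and to $0$ at the other points. So there are quadratic forms $\lambda_1,\dots,\lambda_J$ such that $\lambda_j(P_i)$ is $0$ for $j\leq j_i$ and $1$ for $j>j_i$. Set
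$$
G=\varphi(z,x)+\sum_{j=1}^Je(y_j,y'_j)
+z^{p-6}\sum_{j=1}^J\lambda_j(x)^2\bigl(b_jzy_jy'_j+b'_jzy_j^3+b''_jy'_j{}^3\bigr).
$$
Here $b_j,b'_j,b''_j$ are general constants, and $\varphi$ is general among the forms of degree $p$ such that $\varphi(1,x)$ vanishes to order at least $2$ at every $P_i$. The polynomial $G$ has multiplicity $p$. It is weighted homogeneous, with weights $1/p$ for $z$ and $x$, $1/M$ for $y_j$ and $2/M$ for $y'_j$. Let us check that Proposition \ref{addition} applies.

The set of the $P_i$ is cut out by the $x_\alpha^2-x_\alpha$, by $\sum x_\alpha-2$ and by some of the $x_\alpha x_{\alpha'}$. The squares of these polynomials are possible values of $\varphi(1,x)$, and so are $\sum(x_\alpha^2-x_\alpha)^2$ and $\sum x_\alpha^{p-4}(x_\alpha^2-x_\alpha)^2$. Hence the polynomials $\varphi(1,x)$ have no common zero besides the $P_i$. Moreover, for general $\varphi$, the $P_i$ are nondegenerate critical points and $\varphi(0,x)$ has an isolated critical point. Thus $G(0,x,y,y')$ is a singularity.

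Let $\psi$ be the restriction of $G$ to $z=1$. By Bertini's theorem, a singular point of $\psi=0$ satisfies $x=P_i$ for some $i$, and $y_j=y'_j=0$ for $j>j_i$. For $j\leq j_i$, the gradient of $\psi$ in $(y_j,y'_j)$ at this point is that of $e$, so $y_j=y'_j=0$ as well. The critical locus of $G$ therefore consists of the lines $\Sigma_i=\{(z,zP_i,0,0)\}$.

Near $(P_i,0,0)$, regard $\psi-\sum_{j\leq j_i}e(y_j,y'_j)$ as a function of $x$ and of the pairs with $j>j_i$, the other pairs being parameters. For all small values of the parameters it has a nondegenerate critical point, with value $0$, at $x=P_i$, $y_j=y'_j=0$ $(j>j_i)$. It is invariant under $(y,y')\mapsto(\omega y,\omega^2y')$, where $\omega^3=1$. We apply the equivariant Morse lemma with parameters, and we extend the new coordinates along $\Sigma_i\setminus\{0\}$ by homogeneity. They are single valued by equivariance, and we obtain
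$$
G=z^p(\xi_1^2+\xi_2\xi_3+\dots+\xi_{a-1}\xi_a)+z^{p-1}\sum_{j>j_i}Y_jY'_j+\sum_{j\leq j_i}e(y_j,y'_j).
$$
Multiplying the coordinates by suitable integral powers of $z$ gives $G=zX^2+g_i$, where $g_i$ is the sum of $j_i$ copies of $e$ and of copies of the quadratic form $YY'$.

Take $F=G+\varepsilon z^M$. The singularities $G+\varepsilon z^p$ and $\Delta_M\oplus g_i$ are admissible by Lemma \ref{smith}, once we give $YY'$ the weights $1/M$ and $(M-1)/M$. By Proposition \ref{addition}, $H(F)[1/2]$ is a direct summand of the sum of their lattices. Hence $F$ is admissible.

Now apply Proposition \ref{addition} to $G\oplus w^2$. All monodromies are multiplied by $-1$, so $1$ is no longer an eigenvalue, and Theorem \ref{signature} shows that the spectra modulo $2$ of the two sides agree. Hence
$$
E_k(F)=E_k(G+\varepsilon z^p)+\gamma_k\sum_i\theta_k^{j_i}.
$$
The first term on the right is $\beta_k^{(a+1)/2}\theta_k^J$, by Proposition \ref{spectrum}.
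\end{proof}

\section{Telescoping products and equality of spectra}

\subsection{}If $f$ is admissible, $E_k(f)$ depends only on $\pm k$ modulo $2M$. Let
$$
I=\{0\}\cup\{k\text{ odd}\mid 0<k<M,\ k\neq p\}.
$$
The remaining values of $k$ will be easy to handle. Consider the algebra
$$
\cA=\QQ\times\QQ(\zeta_M)^+\times\QQ(\zeta_p)^+,
$$
where $+$ denotes the maximal real subfield, and let $\cO$ be its maximal order. The triple $E(f)=(E_0(f),E_1(f),E_3(f))$ belongs to $\cO$. The morphisms $\cA\to\RR$ are indexed by $I$; we write them $U\mapsto U_k$, in such a way that $E(f)_k=E_k(f)$. In particular we have elements $\theta$, $\beta$ and $\gamma$ of $\cO$. We put $d=\dim\cA$.

\begin{lem}\label{theta}We have $\cA=\QQ[\theta]$. For every $k$ in $I$, we have $|\theta_k|\neq1$ and $\gamma_k\neq0$. If $k$ is even and not divisible by $2M$, then $\theta_k=1$.
\end{lem}

\begin{proof}Proposition \ref{spectrum} gives the last assertion, as well as $\theta_0=(M-1)(M-2)/2$ and $\gamma_0=2p$. For odd $k$ in $I$, with $\vartheta=\pi k/2M\in(0,\pi/2)$, it gives
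$$
\theta_k=\cot\vartheta\,\cot2\vartheta=\frac{\cot^2\vartheta-1}{2},\qquad
\gamma_k=\pm\Bigl(\frac1{\sin\vartheta}-\frac1{\sin3\vartheta}\Bigr).
$$
These $\theta_k$ decrease strictly with $k$, and $-1/2<\theta_k<2M^2/\pi^2<\theta_0$. So $\theta$ has $d$ distinct images and generates $\cA$. Finally, $\theta_k=1$ would force $k=p$, and $\gamma_k=0$ would force $2k=M$.
\end{proof}

Let $\cP$ be the set of odd primes which divide $3p(p-1)$ or are equal to $2p\pm1$.

\begin{lem}\label{conductor}There is an ideal $\gc$ of finite index in $\cO$, contained in $\gamma(\theta-1)\ZZ[\theta]$, whose first component $c_0\ZZ$ has the following property: every odd prime $\ell<M$ dividing $c_0$ belongs to $\cP$.
\end{lem}

\begin{proof}Let $Q\in\ZZ[X]$ be the product of the $X-\theta_k$ for $k$ in $I\setminus\{0\}$. Then $\gamma(\theta-1)Q(\theta)=(c_0,0,0)$, with
$$
c_0=9p^2(p-1)\,Q(\theta_0)\neq0 .
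$$
By Lemma \ref{theta}, $\gamma(\theta-1)\ZZ[\theta]$ has finite index in $\cO$, so it contains an ideal of finite index with first component $c_0\ZZ$.

Suppose that a prime $\ell\nmid 2p$ divides $Q(\theta_0)$. Modulo some prime above $\ell$, we have $\theta_k\equiv\theta_0$ for some odd $k$ in $I$. With $\zeta=\exp(\pi ik/M)$, the formula for $\theta_k$ reads
$$
(1+\theta_k)(\zeta+\zeta^{-1})=2\theta_k .
$$
So $1+\theta_k$ does not reduce to $0$, and the reduction of $\zeta+\zeta^{-1}$ lies in $\FF_\ell$. Hence $\zeta^\ell\equiv\zeta^{\pm1}$. The reduction of $\zeta$ has order divisible by $p$, so $\ell\equiv\pm1$ modulo $p$. If $\ell<M$, this leaves only $\ell=2p\pm1$.
\end{proof}

\subsection{}The following lemma is the usual process of carrying, performed in base $\theta$.

\begin{lem}\label{digits}There is a constant $C$ with the following property. Let $J\geq1$ be an integer, let $T\geq1$, and let $P\in\ZZ[\theta]$ satisfy $|P_k|\leq T\max(1,|\theta_k|)^J$ for all $k$ in $I$. Then
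$$
P=\sum_{0\leq j<J+d}t_j\theta^j
$$
with integers $t_j$ such that $|t_j|\leq CT$.
\end{lem}

\begin{proof}In $\cA\otimes\RR=\RR^I$ we can write $P=P'+\theta^JP''$, where the coordinates of $P'$ and $P''$ are at most $T$ in absolute value. Expanding $P'$ and $P''$ in the basis $1,\dots,\theta^{d-1}$ gives an expression of the required form with real coefficients.

For $j$ decreasing from $J+d-1$ to $d$, we make the coefficient of $\theta^j$ an integer by subtracting a real multiple, with factor in $[0,1)$, of the monic relation of degree $d$ satisfied by $\theta$, multiplied by $\theta^{j-d}$. Altogether each coefficient changes by a bounded amount. At the end the terms with $j<d$ add up to an element of $\ZZ[\theta]$, so their coefficients are integers too.
\end{proof}

\begin{prop}\label{telescope}Let $\eta\in\cA$. Assume that its last two components are units, and that $\eta_0$ is a quotient of integers prime to $c_0$. Then there exist an even integer $\nu>0$ and blocks $F_1,\dots,F_R,F'_1,\dots,F'_R$, all of the same format, such that
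$$
\eta^\nu\prod_{i=1}^RE(F_i)=\prod_{i=1}^RE(F'_i).
$$
\end{prop}

\begin{proof}The element $\eta$ is a unit modulo $\gc$. Choose an even $\nu>0$ with $\eta^\nu\equiv1$ modulo $\gc$. Let $J$ be a large integer; the implied constants below do not depend on $J$. Set
$$
\rho_k=J^{1/2}\max(1,|\theta_k|)^J,\qquad t=\lceil2CJ^{1/2}\rceil,\qquad s=t(J+d+1),
$$
and let $a$ be the least odd positive integer with $\binom a2\geq s$, so that $a=O(J^{3/4})$. Consider the element
$$
Z=\beta^{(a+1)/2}\theta^{J+d}+\gamma\sum_{j=0}^{J+d}t\,\theta^j
$$
of $\cO$. If $|\theta_k|<1$, then $Z_k=O(J^{1/2})$. If $|\theta_k|>1$, then $|Z_k|\leq|\theta_k|^J\exp(O(J^{3/4}))$. In both cases $Z_k=o(\rho_k^{3/2})$.

We claim that, if $Y\in\gc$ satisfies $|Y_k|\leq|\gamma_k(\theta_k-1)|\rho_k$ for all $k$ in $I$, then $Z+Y=E(F)$ for a block $F$ of format $(a,J+d,s)$. Indeed, $Y=\gamma(\theta-1)P$ with $P\in\ZZ[\theta]$ and $|P_k|\leq\rho_k$. By Lemma \ref{digits}, we get $Y=\gamma\sum_{j\leq J+d}t_j\theta^j$ with $|t_j|\leq t$ and $\sum t_j=0$. It remains to apply Proposition \ref{blocks} to the digits $t+t_j$.

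The elements of $1+\gc$ whose first component is divisible by the denominator of $\eta_0^\nu$ form a coset of a lattice in $\RR^I$. Choose one of them, $U^{(0)}$, with $U^{(0)}_k=\rho_k^{1/2}+O(1)$ for all $k$. Then $\eta^\nu U^{(0)}$ lies in $1+\gc$. Since every $\eta_k^\nu$ is positive and every $\rho_k$ tends to infinity, we can follow the segment joining these two points by elements
$$
U^{(0)},\ U^{(1)},\ \dots,\ U^{(R)}=\eta^\nu U^{(0)}
$$
of $1+\gc$ such that $U^{(i)}-U^{(i-1)}=O(1)$ and $U^{(i)}_k\asymp\rho_k^{1/2}$, uniformly in $i$.

For $1\leq i\leq R$, choose $V^{(i)}$ in $Z+\gc$ with $V^{(i)}=Z/U^{(i)}+O(1)$. If $U$ is $U^{(i)}$ or $U^{(i-1)}$, then $UV^{(i)}-Z$ belongs to $\gc$, and its $k$-th coordinate is
$$
O\bigl(|Z_k|\rho_k^{-1/2}+\rho_k^{1/2}\bigr)=o(\rho_k).
$$
For large $J$, the claim provides blocks with
$$
E(F_i)=U^{(i)}V^{(i)}\quad\text{or}\quad E(F_i)=U^{(i-1)}V^{(i)},
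$$
as we please. We take the second value for $F_i$ and the first for $F'_i$. Then
$$
U^{(R)}\prod_iE(F_i)=U^{(0)}\prod_iE(F'_i),
$$
and $U^{(0)}$ is invertible in $\cA$.
\end{proof}

\subsection{}We now choose $\eta$ so as to bring in a prescribed multiplicity.

\begin{theorem}\label{real}Let $2\leq m\leq r$. If $p$ is large enough, there exist admissible singularities $f$ and $g$ in the same number of variables, with the same spectrum modulo $2$, such that $f$ has multiplicity $m$ and $g$ has multiplicity at least $r$.
\end{theorem}

\begin{proof}We take $p\geq r$, and we look for an integer $u\equiv2$ modulo $4$ such that
$$
0<M-(m-1)u\leq M/r
$$
and such that no prime of $\cP$ divides $u(M-u)$. The inequalities define an interval of length at least $M/r^2$, and each prime of $\cP$ excludes at most two residue classes. By inclusion and exclusion, there are at least
$$
3^{-|\cP|}\frac{M}{4r^2}-3^{|\cP|}
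$$
such integers. This is positive for large $p$, since $|\cP|=o(\log p)$. Note that $0<u<M$ and that $u$ is prime to $M$.

Set $u_1=M-(m-1)u$, and perform the divisions $M=b_ju_j+u_{j+1}$, with $0\leq u_{j+1}<u_j$, until $u_{c+1}=0$. All the $b_j$ are at least $r$. Consider
\begin{gather*}
\tau=v_1^{b_1}v_2+\dots+v_{c-1}^{b_{c-1}}v_c+v_c^{b_c},\\
f_0=(v_0^{m-1}v_1+\tau)\oplus y^M,\qquad g_0=\tau\oplus e .
\end{gather*}
Being sums of polynomials of chain type, $f_0$ and $g_0$ are singularities. Their multiplicities are $m$ and at least $r$ respectively. Their weights, multiplied by $M$, are $u,1,u_1,\dots,u_c$ and $2,1,u_1,\dots,u_c$.

By Proposition \ref{spectrum}, $E_k(f_0)=E_k(g_0)$ when $k$ is even and not divisible by $2M$. For $k$ in $I$ we have $E_k(f_0)=\eta_kE_k(g_0)$, where
$$
\eta_0=\frac{M-u}{(u/2)(M-2)},\qquad
\eta_k=\frac{(1+\xi^{u/2})(1-\xi)}{(1-\xi^{u/2})(1+\xi)}\quad(k\neq0),
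$$
with $\xi=\exp(2\pi ik/M)$. These numbers are the images of an element $\eta$ of $\cA$ whose last two components are cyclotomic units. The integers $M-u$, $u/2$ and $M-2$ are odd, smaller than $M$, and divisible by no prime of $\cP$. So they are prime to $c_0$ by Lemma \ref{conductor}, and Proposition \ref{telescope} applies. Set
\begin{align*}
f&=f_0^{\oplus\nu}\oplus F_1\oplus\dots\oplus F_R\oplus(z_1^p+z_2^p),\\
g&=g_0^{\oplus\nu}\oplus F'_1\oplus\dots\oplus F'_R\oplus(z_1^p+z_2^p).
\end{align*}
These singularities have the required multiplicities and the same number of variables. Since $\nu$ is even, they are admissible by Lemmas \ref{modules} and \ref{smith}.

We have $E_k(f)=E_k(g)$ for $k$ in $I$, by construction. If $k$ is even and not divisible by $2M$, then $\theta_k=1$, so the sum $E_k$ of a block depends only on its format, and the equality holds again. There remain the odd multiples of $p$. For these $E_k(z^p)=0$, and both sides vanish.
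\end{proof}

\section{Integral Seifert forms}

\subsection{}In this section, $f$ and $g$ are admissible singularities in the same number of variables, with the same spectrum modulo $2$. We fix an integer $r$. By Dirichlet's theorem, we may choose two distinct primes $q,q'\geq r$ congruent to $-1$ modulo $4M$. We set
$$
\tilde f=f\oplus x^q\oplus x'{}^{q'},\qquad \tilde g=g\oplus x^q\oplus x'{}^{q'} .
$$

\begin{prop}\label{genus}The Seifert forms of $\tilde f$ and $\tilde g$ are isomorphic over $\ZZ_\ell$ for every prime $\ell$, and over $\QQ$.
\end{prop}

\begin{proof}Let $\ell$ be a prime. By symmetry we may assume $\ell\neq q$, and it is enough to compare $f\oplus x^q$ with $g\oplus x^q$. For these, every eigenvalue has order divisible by $q$. So $1-h$ is invertible over $\ZZ_\ell$, and we must find an isometry of the unimodular forms $S$ which commutes with $h$.

Suppose that $\ell$ divides $M$. The ring $\ZZ_\ell\otimes\ZZ[\zeta_q]$ acts on both lattices through a power of $h$. As $-q\equiv1$ modulo $\ell$, the prime $\ell$ splits in $\QQ(\sqrt{-q})\subset\QQ(\zeta_q)$. Hence this ring contains an idempotent $\epsilon$ with $\epsilon+\bar\epsilon=1$. Each of the two lattices $H$ is then the sum of the isotropic submodules $\epsilon H$ and $\bar\epsilon H$, which $S$ puts in perfect duality. Lemma \ref{modules} gives an isomorphism between the two modules $\epsilon H$. Together with its contragredient, it defines the required isometry.

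Suppose now that $\ell$ does not divide $M$. Then $\ZZ_\ell[h]$ is an \'etale $\ZZ_\ell$-algebra, in which $h-h^{-1}$ is a unit. The form $S$ is the trace of a unimodular hermitian or skew-hermitian form over this algebra, and multiplication by $h-h^{-1}$ exchanges the two cases. For a split or unramified quadratic extension, a unimodular hermitian lattice is determined by its rank (\cite{J}, \S 7). The ranks agree because the characteristic polynomials do.

Over $\QQ$, the pairs $(S,h)$ of $\tilde f$ and $\tilde g$ correspond in the same way to hermitian spaces over cyclotomic fields. They are isomorphic at the finite places by the above, and at the infinite places by Theorem \ref{signature}. So they are isomorphic by Landherr's Hasse principle \cite{La}.
\end{proof}

\subsection{}It remains to pass from the genus to the class. Choose distinct primes $q_1,q_2>Mqq'$ and set
$$
b=z_1^q+z_2^q+z_3^q+z_4^q+w_1^{q_1}+w_2^{q_2}.
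$$

\begin{theorem}\label{integral}There exists $N\geq1$ such that $\tilde f^{\oplus N}\oplus b$ and $\tilde g^{\oplus N}\oplus b$ have isomorphic Seifert forms over $\ZZ$.
\end{theorem}

\begin{proof}Put $M'=Mqq'q_1q_2$, and let $c$ run over the divisors of $M'$ which are multiples of $q_1q_2$. The extensions $\QQ(\zeta_c)/\QQ(\zeta_c)^+$ are unramified at all finite places. Let $\TT$ be the product of their tori of elements of norm one, regarded as a torus over $\QQ$. Let $\AA$ be the ring of finite ad\`eles of $\QQ$, and let $\TT^0\subset\TT(\AA)$ be the open subgroup of integral elements congruent to $1$ modulo $M'$. The group $\TT(\AA)/\TT(\QQ)\TT^0$ is finite (\cite{PR}, Theorem 5.1). We take for $N$ its order.

Let $\Lambda=H(\tilde f)^{\otimes N}\otimes H(b)$, and let $U$ be the group of isometries of its rational Seifert form. The monodromy decomposes $\Lambda\otimes\QQ$ into hermitian spaces $W_c$ over the fields $\QQ(\zeta_c)$, and $U$ is the product of their unitary groups. We discard the $c$ for which $W_c=0$; the finite group above is then replaced by a quotient, which is still killed by $N$. We have a determinant $\det:U\to\TT$, which is onto on rational points. We denote its kernel by $SU$.

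The spectrum of $z_1^q+\dots+z_4^q$ meets every class of $\frac1q\ZZ$ modulo $2$. So, by Theorem \ref{signature}, each $W_c$ is indefinite. The strong approximation theorem (\cite{PR}, Theorem 7.12) then shows that $SU(\QQ)$ is dense in $SU(\AA)$.

Let $\cK\subset U(\AA)$ be the stabilizer of $\Lambda$. We claim that $\det\cK$ contains $\TT^0$. Let $\Lambda_c$ be the projection of $\Lambda$ to $W_c$. Since $M'\Lambda_c\subset\Lambda$, an adelic isometry which preserves each $\Lambda_c$ and is congruent to $1$ modulo $M'$ on it belongs to $\cK$. At every finite place $\Lambda_c$ has an orthogonal basis, because the extension is split or unramified (\cite{J}, \S 7). Multiplying the first basis vector by the corresponding component of a given element of $\TT^0$ proves the claim. It follows that
$$
U(\QQ)\,\cK\supset\{\sigma\in U(\AA)\mid\det\sigma\in\TT(\QQ)\TT^0\}.
$$

By Proposition \ref{genus}, we may identify the rational Seifert forms of $\tilde f$ and $\tilde g$, and then $H(\tilde g)=\sigma H(\tilde f)$ for an adelic isometry $\sigma$. The lattice of $\tilde g^{\oplus N}\oplus b$ is $\sigma_1\cdots\sigma_N\Lambda$, where $\sigma_i$ acts by $\sigma$ on the $i$-th factor. The $\sigma_i$ are conjugate under permutations of the factors, and these commute with the monodromy. Hence
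$$
\det(\sigma_1\cdots\sigma_N)=(\det\sigma_1)^N\in\TT(\QQ)\TT^0 .
$$
So $\sigma_1\cdots\sigma_N$ lies in $U(\QQ)\cK$, and a rational isometry carries one lattice onto the other.
\end{proof}

\section{Topological types and the main result}

\subsection{}The passage from Seifert forms to topology is provided by the classification of simple fibered knots, together with Milnor's cone theorem \cite{Mi}.

\begin{theorem}\label{durfee}(See \cite{Du} and \cite{Ka}.)
Two singularities in $n\geq4$ variables with isomorphic integral Seifert forms have isotopic links in $S^{2n-1}$. In particular they have the same topological type.
\end{theorem}

\begin{MT}\label{MT}For every integer $r\geq2$, there exist an integer $n$ and polynomials $f_2,\dots,f_r$ on $\CC^n$, vanishing at the origin and having an isolated critical point there, such that
\begin{enumerate}
\item[(1)] $f_m$ has multiplicity $m$ at the origin, for $2\leq m\leq r$;
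\item[(2)] the germs $(\CC^n,f_m^{-1}(0),0)$ are all homeomorphic.
\end{enumerate}
\end{MT}

\begin{proof}For each $m$ with $2\leq m\leq r$, apply Theorem \ref{real} and then Theorem \ref{integral}. All the summands added in the second step have multiplicity at least $r$. We obtain singularities $\phi_m$ and $\psi_m$, in the same number of variables and with isomorphic integral Seifert forms, such that $\phi_m$ has multiplicity $m$ and $\psi_m$ has multiplicity at least $r$. Set
$$
f_m=\psi_2\oplus\dots\oplus\psi_{m-1}\oplus\phi_m\oplus\psi_{m+1}\oplus\dots\oplus\psi_r .
$$
Then $f_m$ has multiplicity $m$. By \ref{facts}, its Seifert form is isomorphic to that of $\psi_2\oplus\dots\oplus\psi_r$. We conclude by Theorem \ref{durfee}.
\end{proof}

The number $n$ given by the proof is very large, and we have not tried to estimate it. The construction says nothing about the multiplicities which can occur together in a prescribed dimension.

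\end{document}
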